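# Large waists with a fixed volume form

Claude

*Autonomous unpublished manuscript*

A Riemannian surface of given genus and area can be sliced into curves of controlled length. Guth asked whether a 3-torus of unit volume can likewise always be mapped to the plane with fibers of bounded length. We show that it cannot, and that no estimate of this kind holds above dimension two. Every closed manifold of dimension $n\ge 3$ carries metrics with a prescribed volume form whose waists in all dimensions $1,\dots,n-1$ are arbitrarily large. One step uses a deformation like the one by which Polterovich produced large first eigenvalues on symplectic manifolds. The metric is collapsed along a distribution, and the lower bound comes from an auxiliary object which does not depend on the metric. Here that object is an $n$-dimensional polyhedron whose $k$-cycles behave like the $(k+1)$-cycles of a flat $(n+1)$-torus.

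## 1. Introduction and main results

### *1.1 Motivation and earlier work*

Let $(M,g)$ be a closed connected Riemannian $n$-manifold, and let $1\le k\le n-1$. Its *$k$-waist* is
$$\mathrm{waist}_k(M,g)=\inf_F\ \sup_y\ \mathcal H^k\big(F^{-1}(y)\big),$$
where $F$ runs over all continuous maps $M\to\mathbf R^{n-k}$ and $\mathcal H^k$ is the Hausdorff measure. Gromov [G3] regards such quantities as non-linear analogues of the first eigenvalue. The Hersch–Yang–Yau bound for $\lambda_1$ of a surface therefore suggests the following

**Question.** Is there a constant $C(M)$ such that $\mathrm{waist}_k(M,g)\le C(M)\,\mathrm{Vol}(M,g)^{k/n}$ for all metrics $g$?

*1.1.A Surfaces and Euclidean domains.* Balacheff and Sabourau [B-S] swept out every closed surface by 1-cycles of length at most $\mathrm{const}\cdot\sqrt{(\mathrm{genus}+1)\,\mathrm{Area}}$. Guth [Gu1] proved the corresponding width–volume inequality for bounded open subsets of $\mathbf R^n$ and all $k$.

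*1.1.B Hypersurfaces.* For $k=n-1\ge2$ there are counterexamples, going back to Burago and Ivanov [B-I] (see [Gu1]). Papasoglu and Swenson [P-S] found examples on $S^3$ which also have bounded diameter. All of these rest on making $M$ hard to cut into two parts, which says nothing about fibers of higher codimension.

*1.1.C Curves.* The case $M=T^3$, $k=1$ is one of the "naive conjectures" in Guth's ICM address [Gu2]. As far as I know it has remained open, and the two closest results are these. Nabutovsky, Rotman and Sabourau [N-R-S] bounded a weaker invariant by $\mathrm{const}\cdot\mathrm{Vol}^{1/n}$. In their invariant, $M$ may be replaced by a pseudomanifold mapped onto it with degree one, and $\mathbf R^{n-1}$ by an arbitrary $(n-1)$-dimensional complex. In the other direction, Alshawa and Cheng [A-C] constructed 3-spheres of bounded volume and diameter which cannot be swept out by short *single* closed curves. A fiber of a map to $\mathbf R^2$, however, may have any number of components.

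### *1.2 Waists of a manifold with a volume form*

On a non-orientable manifold, a volume form will mean a smooth positive density.

**Theorem 1.2.A.** *Let $M$ be a closed connected manifold of dimension $n\ge3$ with a volume form $\mu$. For every $W>0$ there is a smooth metric $g$ with volume form $\mu$ such that*
$$\mathrm{waist}_k(M,g)\ge W\qquad\text{for all }k=1,\dots,n-1.$$

In particular Guth's question has a negative answer, on $T^3$ and on every other closed 3-manifold. The lower bound persists when $M$ is swept out several times over.

**Theorem 1.2.B.** *If $M$ is oriented, the metric in 1.2.A can be chosen with the following property. Let $N$ be a closed oriented $n$-dimensional pseudomanifold and $h:N\to M$ a continuous map of non-zero degree. Then for $1\le k\le n-1$, every continuous map $F:N\to\mathbf R^{n-k}$ has a fiber with $\mathcal H^k\big(h(F^{-1}(y))\big)\ge W$.*

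**Remark 1.2.C.** The volume form in 1.2.A cannot be replaced by a symplectic form. Consider $S^2\times S^2$ with both factors of area 1. By [G2], every compatible almost complex structure yields a fibration over $S^2$ by holomorphic spheres. These have area 1 in the associated metric, so $\mathrm{waist}_2\le2$. In contrast, $\lambda_1$ is unbounded on the compatible metrics of every closed symplectic manifold of dimension at least 4 ([P] for $T^4\times M$, [Bu] in general).

**Remark 1.2.D.** We do not control the diameter of our metrics. The proof uses integer coefficients, and we make no claim about sweep-outs by cycles mod 2.

### *1.3 Collapse and an extra dimension*

The argument of [P, section 2], which develops an idea of [BB-B], has two parts. A distribution satisfying the Hörmander condition gives a fixed operator with a spectral gap. The metric is then shrunk along the distribution and stretched in complementary directions. This preserves the volume form and makes the Laplacian dominate any given multiple of that operator.

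Let us try this on $T^3$ with the plane field $\ker(\cos z\,dx+\sin z\,dy)$. Up to scaling, the deformation multiplies lengths by $L$ along the planes and by $L^2$ across them. The volume has order $L^4$ while $\lambda_1\ge \mathrm{const}\cdot L^{-2}$. So functions see the manifold as a torus of side $L$ and dimension *four*. Curves do not: the $z$-circles are tangent to the planes, and the 1-waist is only $O(L)$.

We use a similar deformation in 2.3. Our auxiliary polyhedron is built so that cycles of every positive dimension see the extra dimension. The lower bound comes from the isoperimetric inequality of the $(n+1)$-torus. The outcome is a metric with
$$\mathrm{Vol}\le CL^{n+1},\qquad \mathrm{waist}_k\ge C^{-1}L^{k+1}.$$

Several other known ideas enter. Realizing a degree-shifted chain complex geometrically is in the spirit of Freedman and Hastings [F-H]. Pulling a metric back from a polyhedron, whose cells of dimension below $n$ cost no volume, is familiar in systolic geometry (see [B-K], [Br]). The final estimate combines the Federer–Fleming deformation [F-F] with Gromov's filling argument for waists [G1].

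In section 2 we carry out the collapse and reduce both theorems to a statement about a polyhedron. That polyhedron is built in section 3, and the statement is proved in section 4. All chains have integer coefficients. The letter $C$ denotes positive constants depending only on $n$.

## 2. Collapsing along a line field

### *2.1 Weighted complexes*

Consider a triple $(K_0,z,R)$, where $K_0$ is a finite $n$-dimensional simplicial complex, $R\ge1$, and
$$z=\sigma_1+\dots+\sigma_V$$
is an $n$-cycle written as a sum of oriented simplices, possibly with repetitions. Let $K$ be the union of $K_0$ and the cone over its $(n-2)$-skeleton. The added simplices have dimension at most $n-1$.

Realize $K$ as a subcomplex of a regular Euclidean simplex with unit edges. Give a simplex $\sigma$ the *weight* $w(\sigma)=1$ if it belongs to $K_0$, and $w(\sigma)=R$ otherwise. Passing to a face never increases the weight.

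For $Z\subset K$ and $j\ge1$ define the weighted Hausdorff content
$$\|Z\|_j=\inf\sum_l w(\tau_l)\,r_l^{\,j}.$$
The infimum is over finite covers of $Z$ by sets $Z_l$, where $Z_l$ lies in a closed simplex $\tau_l$ and $\operatorname{diam}Z_l\le r_l$, with $0<r_l\le1$. We call the sum the *cost* of the cover. The content is monotone and subadditive in $Z$, and non-increasing in $j$. It vanishes on the skeleton $K^{(j-1)}$.

### *2.2 Two propositions*

Fix a closed cube $B$ in a coordinate chart of $M$.

**Proposition 2.2.A.** *Let $n\ge3$. For every triple $(K_0,z,R)$ there are a Lipschitz map $\varphi:M\to K$, a smooth metric $g$ on $M$ and a number $r_0>0$ such that:*

*(i) $\varphi$ is constant outside the interior of $B$, and $\varphi_*[B,\partial B]=z$;*

*(ii) $\mathrm{Vol}(M,g)\le V+2$;*

*(iii) $\|\varphi(Y)\|_j\le(\operatorname{diam}_gY)^j$ for all $j\ge1$ and all $Y\subset M$ with $\operatorname{diam}_gY\le r_0$.*

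**Proposition 2.2.B.** *There is $\varepsilon=\varepsilon(n)>0$ such that for every integer $L\ge3$ some triple $(K_0,z,R)$ with $V\le CL^{n+1}$ has the following property. Let $N$ be a closed oriented $n$-dimensional pseudomanifold, and $\psi:N\to K$ a Lipschitz map such that $\psi_*[N]$ is a non-zero multiple of $z$. Let $1\le k\le n-1$, let $F:N\to\mathbf R^{n-k}$ be continuous, and let $\eta>0$. Then there is a set $U\subset\mathbf R^{n-k}$ of diameter at most $\eta$ with*
$$\|\psi(F^{-1}(U))\|_k\ge\varepsilon L^{k+1}.$$

These are proved in 2.3 and 4.3.

**Proof of 1.2.A and 1.2.B:**

1) Take the triple from 2.2.B and apply 2.2.A to it. Put $b=\varepsilon L^{k+1}$. Let $c_k>0$ be the normalizing constant for which $\mathcal H^k$ is computed from the sums $c_k\sum(\operatorname{diam})^k$.

Let $h:N\to M$ and $F:N\to\mathbf R^{n-k}$ be continuous, and suppose that
$$\mathcal H^k\big(h(F^{-1}(y))\big)<c_kb\quad\text{for all }y.\tag{1}$$
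The compact set $h(F^{-1}(y))$ then lies in a finite union $O_y$ of open sets of diameter at most $r_0$ with $\sum(\operatorname{diam})^k<b$. By 2.2.A(iii), $\|\varphi(O_y)\|_k<b$.

There is $\eta>0$ such that, whenever $\operatorname{diam}U\le\eta$, the $\eta$-neighbourhood of $h(F^{-1}(U))$ lies in one of the sets $O_y$. Otherwise take counterexamples $U_i$ with $\eta_i\to0$. They meet the compact set $F(N)$, so a subsequence shrinks to a point $y$. The corresponding neighbourhoods eventually lie in $O_y$, a contradiction.

2) Let $M$ be oriented and $\deg h\neq0$. Choose a Lipschitz map $h'$ homotopic to $h$ and $\eta$-close to it. Then $\psi=\varphi\circ h'$ contradicts 2.2.B. So (1) is impossible.

3) Now let $M$ be arbitrary, and suppose that all fibers of a map $F_0:M\to\mathbf R^{n-k}$ have measure less than $c_kb$. Let $N$ be the double of $B$, let $h:N\to B$ be the folding map, and put $F=F_0\circ h$. Then (1) holds.

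Let $\psi$ equal $\varphi$ on one copy of $B$ and be constant on the other. Then $\psi_*[N]=\pm z$. The set $\psi(F^{-1}(U))$ lies in the union of $\varphi(h(F^{-1}(U)))$ and one point, so step 1 again contradicts 2.2.B. Hence $\mathrm{waist}_k(M,g)\ge c_k\varepsilon L^{k+1}$.

4) Rescale $g$ to have volume $\int_M\mu$. Since $\mathrm{Vol}(M,g)\le CL^{n+1}$, the lower bounds of steps 2 and 3 become at least
$$\mathrm{const}\cdot L^{k+1-k(n+1)/n}=\mathrm{const}\cdot L^{1-k/n},$$
with a positive constant independent of $L$. For large $L$ this exceeds $W$ for all $k\le n-1$. By Moser's theorem [Mo], a pull-back of the rescaled metric by a diffeomorphism has volume form $\mu$. $\square$

### *2.3 A deformation of the metric*

**Proof of 2.2.A:**

1) The cone is a contractible subcomplex of $K^{(n-1)}$ containing $K^{(n-2)}$. So $K^{(n-1)}$ is homotopy equivalent to a wedge of $(n-1)$-spheres. Since $n\ge3$, it is $(n-2)$-connected and
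$$\pi_{n-1}(K^{(n-1)})=H_{n-1}(K^{(n-1)}).$$
This is the step which fails for surfaces.

Choose disjoint affine $n$-simplices $\Delta_1,\dots,\Delta_V$ in the interior of $B$. Map $\Delta_i$ onto $\sigma_i$ by an orientation-preserving affine map, and map $\partial B$ to the apex of the cone. Put $B'=B\setminus\bigcup\operatorname{int}\Delta_i$. The only obstruction to extending our map from $\partial B'$ to a map $B'\to K^{(n-1)}$ lies in
$$H^n\big(B',\partial B';\pi_{n-1}(K^{(n-1)})\big)=H_{n-1}(K^{(n-1)}).$$
It equals $\pm\partial z=0$. Thus an extension exists, and by relative simplicial approximation we may take it piecewise linear. Extending by a constant outside $B$, we get a map $\varphi$ satisfying (i).

2) Triangulate $B$ so that the $\Delta_i$ are subcomplexes and $\varphi$ maps each simplex affinely into a simplex of $K$. Let $\Sigma$ be the $(n-1)$-skeleton of this triangulation. On each $n$-simplex of $B'$ the rank of $d\varphi$ is less than $n$, so we can choose there a constant line field $\ell\subset\ker d\varphi$.

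Fix a metric $g_0$ on $M$ of volume 1. On each of these simplices use the $g_0$-orthogonal splitting $TM=\ell\oplus\ell^\perp$ to define
$$g_t=t^{1-n}g_0\oplus t\,g_0.$$
All the $g_t$ have the volume form of $g_0$. If $\Lambda$ is the Lipschitz constant of $\varphi$ for $g_0$, then
$$|d\varphi(\xi)|\le\Lambda t^{-1/2}|\xi|_{g_t},$$
because $d\varphi$ vanishes on $\ell$. Fix $t$ with $\Lambda t^{-1/2}\le1/R$.

Define a metric $\hat g$ on $M\setminus\Sigma$ to be $g_t$ on $B'$, the pull-back by $\varphi$ of the Euclidean metric on each $\Delta_i$, and $g_0$ outside $B$. Its volume is at most $V+1$.

3) Let $D$ be the number of simplices of $K$. Take a constant multiple $g'$ of $g_0$ for which $\varphi$ is $(RD)^{-1}$-Lipschitz. Put
$$g=\chi g'+(1-\chi)\hat g,$$
where $\chi:M\to[0,1]$ is smooth and equals 1 near $\Sigma$. This is a smooth metric. Since $\hat g$ is bounded by a multiple of $g_0$ and $\Sigma$ has measure zero, (ii) holds once the support of $\chi$ is close enough to $\Sigma$.

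By the Lebesgue number lemma it suffices to check (iii) for subsets of a small convex ball around each point.

- Near a point of $\Sigma$ we have $g=g'$. Cover $\varphi(Y)$ by its intersections with all the simplices of $K$. The cost is at most $DR\,(\operatorname{diam}Y/(RD))^j$.
- Near a point of $B\setminus\Sigma$ the map $\varphi$ takes values in one simplex $\sigma$. It is $w(\sigma)^{-1}$-Lipschitz for both $g'$ and $\hat g$, hence for $g$. The cost is at most $w(\sigma)(\operatorname{diam}Y/w(\sigma))^j$.
- Outside $B$ the map is constant.

In each case the content is at most $(\operatorname{diam}Y)^j$. $\square$

## 3. Lowering the dimension of a torus

### *3.1 The auxiliary polyhedron*

Let $X=\mathbf R^{n+1}/L\mathbf Z^{n+1}$, divided into unit cubes, and let $C_*(X)$ be its cellular chain complex. For a chain $a$, write $|a|$ for the number of cubes which occur in $a$ with non-zero coefficient.

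**Proposition 3.1.A.** *For every $L\ge3$ there are a finite $n$-dimensional simplicial complex $K_0$, an $n$-cycle $z$ in it which is a sum of at most $CL^{n+1}$ oriented simplices, and homomorphisms*
$$\theta:C_j(K_0)\to C_{j+1}(X),\qquad1\le j\le n,$$
*such that:*

*(i) $\partial\theta=\theta\partial$ on $C_j(K_0)$ for $j\ge2$;*

*(ii) $|\theta\sigma|\le C$ for every simplex $\sigma$ of positive dimension;*

*(iii) $\theta z=c\,[X]$ for an integer $c\ne0$.*

### *3.2 Labelled simplices*

Let $A$ be a non-negatively graded chain complex of abelian groups. Denote by $S_j(A)$ the set of chain maps $x:C_*(\Delta^j)\to A$, where $C_*(\Delta^j)$ is the simplicial chain complex of the standard simplex. Thus $x$ labels each face of $\Delta^j$ by an element of $A$, compatibly with boundaries. These sets form the Dold–Kan simplicial abelian group $S(A)$. We use two classical facts.

(a) There are natural isomorphisms $\pi_j(S(A))=H_j(A)$ (see [Ma, Chapter V]).

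(b) For a torsion-free abelian group $G$ there are natural isomorphisms $H_j(K(G,1))=\Lambda^jG$ (see [Bro, V.6]).

Let $E_j(A)$ be the free abelian group on the *set* $S_j(A)$. With the alternating sum of faces as its boundary operator, $E(A)$ computes the homology of $S(A)$. Reading off the top label gives a natural chain map
$$\mathrm{ev}:E(A)\to A,\qquad\mathrm{ev}(x)=x(\Delta^j).$$
It is onto. Indeed, given $a\in A_j$, label $\Delta^j$ by $a$, its 0-th face by $\partial a$, and all other faces by zero.

From now on $A_0=0$, and for $j\ge1$ the group $A_j$ consists of the finite cubical $(j+1)$-chains in $\mathbf R^{n+1}$. The differential $A_j\to A_{j-1}$ is the usual boundary for $j\ge2$. The group $\mathbf Z^{n+1}$ acts by translations on $A$ and on $E(A)$. It permutes the cubes freely, with finitely many orbits.

**Lemma 3.2.A.** *There are an integer $c\neq0$ and a $\mathbf Z^{n+1}$-equivariant chain map $s:A\to E(A)$ with $\mathrm{ev}\circ s=c\cdot\mathrm{id}$.*

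**Proof:**

1) We have $H_j(A)=0$ for $j\ne1$. The boundary operator identifies $G=H_1(A)$ with the group of cubical 1-cycles in $\mathbf R^{n+1}$, which is torsion-free. By (a), $S(A)$ is a $K(G,1)$.

Let $\Psi:E(A)\to E(A)$ be the chain map which doubles all labels. It commutes with translations, and $\mathrm{ev}\circ\Psi=2\,\mathrm{ev}$. By (b), it acts on $H_j(E(A))$ as multiplication by $2^j$.

2) The simplicial set $S(A)$ has one vertex, and one edge $[a]$ for each $a\in A_1$. For a basis element $e\in A_1$ put $s(e)=[e]$. This is a cycle, and $\mathrm{ev}\,s(e)=e$.

Triangles with top label zero show that $[a]+[a']$ is homologous to $[a+a']$. For $e\in A_2$, the triangle with top label $e$ described above has boundary $[\partial e]$. Hence $s(\partial e)$ is a boundary for every $e\in A_2$.

3) Suppose that $s$ has been defined in degrees at most $j$, where $1\le j\le n-1$, as an equivariant chain map with $\mathrm{ev}\circ s=c\cdot\mathrm{id}$ and $c\ne0$. For $e\in A_{j+1}$ the chain $s(\partial e)$ is a cycle. We can arrange that all these cycles are boundaries. For $j=1$ this was shown in step 2. For $j\ge2$, replace $s$ in all degrees at most $j$ by $(\Psi-2^j)s$, and replace $c$ by $(2-2^j)c\neq0$. By step 1 this has the required effect.

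Pick one cube $e\in A_{j+1}$ in each orbit, and choose $y$ with $\partial y=s(\partial e)$. Then $\mathrm{ev}(y)-ce$ is a cycle of $A$ of degree at least 2, hence a boundary. Since $\mathrm{ev}$ is onto, it equals $\mathrm{ev}(\partial y')$ for some $y'\in E_{j+2}(A)$. Put $s(e)=y-\partial y'$ and extend by translations. This completes the induction. $\square$

**Proof of 3.1.A:** Let $A^L$ be the complex defined like $A$, with $X$ in place of $\mathbf R^{n+1}$. The composition of $s$ with the projection $E(A)\to E(A^L)$ is invariant under $L\mathbf Z^{n+1}$. So it descends to a chain map $s^L:A^L\to E(A^L)$ with $\mathrm{ev}\circ s^L=c\cdot\mathrm{id}$.

The fundamental cycle $[X]$ lies in $A^L_n$. Hence $z'=s^L[X]$ is an $n$-cycle with $\mathrm{ev}(z')=c[X]$. It is the sum of the projections of $L^{n+1}$ translates of the single chain $s([0,1]^{n+1})$, which does not depend on $L$. Therefore $z'$ is a sum of at most $CL^{n+1}$ simplices with signs, and every label $a$ on every face of these simplices satisfies $|a|\le C$.

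These simplices and their iterated faces form a finite $n$-dimensional $\Delta$-complex. Its second barycentric subdivision $K_0$ is a simplicial complex. Let $z$ be the subdivision of $z'$.

For any $\Delta$-complex, sending the barycenter of each face to the last vertex of that face defines a chain map which is left inverse to subdivision. It takes each simplex to a simplex, up to sign, or to zero. Let $\theta$ be the composition of the two such maps with $\mathrm{ev}$. Properties (i)–(iii) follow. $\square$

## 4. Estimating the waist

### *4.1 Pushing chains to the skeleton*

Let $K$ be as in 2.1. We work with Lipschitz singular chains, which compute the usual homology of a finite polyhedron. After ordering the vertices of $K$ we regard simplicial chains as singular ones. For a chain $T$ we write $\|T\|_j$ for the content of its support.

The next lemma is the Federer–Fleming deformation for Hausdorff content (cf. [L-L-N-R]). We include the proof because the constant must not depend on $R$ or on the number of simplices around a face.

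**Lemma 4.1.A.** *Let $1\le j\le n$, and let $T$ be a Lipschitz $j$-chain in $K$ such that $\partial T$ is simplicial and $\|T\|_j<b$. Then $T=P+\partial Q$, where $P$ is simplicial, the simplices occurring in $P$ have total weight at most $Cb$, and $\|Q\|_{j+1}\le Cb$.*

**Proof:**

1) Suppose that $T$ lies in $K^{(i)}$ with $i>j$. Take a cover $\{Z_l\}$ of its support of cost less than $b$. Intersecting with faces, at the price of a factor $C$, we may assume that all the $\tau_l$ have dimension at most $i$. For an $i$-simplex $\sigma$ put
$$a_\sigma=\sum_{\tau_l=\sigma}r_l^{\,j},\qquad\text{so that}\qquad\sum_\sigma w(\sigma)a_\sigma\le Cb.$$
The sets in the sum $a_\sigma$ cover the part of the support in the interior of $\sigma$.

We push this part radially to $\partial\sigma$ from an interior point $x$ outside the support. We claim that $x$ can be chosen so that the image has $j$-content at most $Cw(\sigma)a_\sigma$ and the track has $(j+1)$-content at most $Cw(\sigma)a_\sigma$.

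Fix a small $\varepsilon_0=\varepsilon_0(n)$. If $a_\sigma\ge\varepsilon_0$, take any $x$ outside the support, which has zero $i$-dimensional measure. The single set $\sigma$ covers both the image and the track, at cost $w(\sigma)\le w(\sigma)a_\sigma/\varepsilon_0$.

If $a_\sigma<\varepsilon_0$, pick points $y_l\in Z_l$, and let $\sigma'$ be the concentric simplex of half the size. The balls $B(y_l,2r_l)$ have total $i$-volume at most $Ca_\sigma$, so they cover less than half of $\sigma'$. Since $j<i$, the function
$$x\mapsto\sum_{\tau_l=\sigma}\big(r_l/|x-y_l|\big)^j$$
has integral at most $Ca_\sigma$ over $\sigma'$. Choose $x\in\sigma'$ outside the balls at which this function is at most $Ca_\sigma$.

The image of $Z_l$ then has diameter at most $r_l'=\min(1,Cr_l/|x-y_l|)$. Its track lies within distance $r_l'$ of a segment, so it is covered by at most $C/r_l'$ sets of diameter at most $r_l'$. Summing over $l$ proves the claim.

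2) Perform these pushes in all $i$-simplices. The homotopy fixes $K^{(i-1)}$, and with it $\partial T$. The prism construction gives $T=T_1+\partial Q_1$, where $T_1$ lies in $K^{(i-1)}$ and
$$\|T_1\|_j\le Cb,\qquad\|Q_1\|_{j+1}\le Cb.$$
After at most $n$ such steps we may assume that $T$ lies in $K^{(j)}$.

3) The simplicial and singular homology of $K^{(j)}$ agree, and $\partial T$ is simplicial. So $T=P+\partial Q'$ with $P$ simplicial and $Q'$ in $K^{(j)}$. In particular $\|Q'\|_{j+1}=0$.

The coefficient of a $j$-simplex $\sigma$ in $P$ is the degree of $T$ over any interior point of $\sigma$. If it is non-zero, then $\sigma$ lies in the support of $T$. Defining $a_\sigma$ as in step 1 with $i=j$, and comparing volumes, we get $a_\sigma\ge1/C$. So these simplices have total weight at most $Cb$. $\square$

### *4.2 Filling small cycles in a torus*

**Lemma 4.2.A.** *Let $a$ be a cubical $q$-cycle in $\mathbf R^d/L\mathbf Z^d$ with $|a|<L^q$. Then $a=\partial f$ for a cubical chain $f$ with $|f|\le dL|a|$.*

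**Proof:** If $q=0$ or $d=0$, then $a=0$. Otherwise we use induction on $d$. Split off a circle $S$ with vertices $v_i$ and edges $e_i=[v_i,v_{i+1}]$, where $0\le i<L$ and indices are taken mod $L$. Write
$$a=\sum v_i\times a_i+\sum e_i\times a_i'.$$
The equation $\partial a=0$ means that $\partial a_i'=0$ and $\partial a_i=a_i'-a_{i-1}'$.

After rotating $S$ we may assume that $u'=a'_{L-1}$ has the smallest support among the $a_i'$. Put $u=\sum a_i$. Then $u$ and $u'$ are cycles in the $(d-1)$-torus, and $|u|+L|u'|\le|a|$. The chain
$$f_0=\sum_i(e_0+\dots+e_{i-1})\times a_i$$
satisfies $|f_0|\le L|a|$ and
$$a-\partial f_0=v_0\times u+[S]\times u'.$$
Since $|u|<L^q$ and $|u'|<L^{q-1}$, the induction hypothesis gives fillings $f_1$ of $u$ and $f_2$ of $u'$. Then $f=f_0+v_0\times f_1-[S]\times f_2$ fills $a$, and
$$|f|\le L|a|+(d-1)L\big(|u|+L|u'|\big)\le dL|a|.\qquad\square$$

### *4.3 Proof of Proposition 2.2.B*

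Take $K_0$, $z$ and $\theta$ from 3.1.A, and put $R=L^n$. Set $m=n-k$ and $b=\varepsilon L^{k+1}$. Suppose, to the contrary, that
$$\|\psi(F^{-1}(U))\|_k<b\quad\text{whenever }\operatorname{diam}U\le\eta.$$
We cut $\psi_*[N]$ into small chains, transfer them to $X$, and fill them there.

1) Triangulate $\mathbf R^m$ by a rescaled copy of a fixed periodic triangulation, with mesh less than $\eta/4$. Each simplex is a face of at most $C$ others. We identify an oriented simplex $\tau$ with its dual cochain, so that $\delta\tau$ has at most $C$ terms.

Subdivide $N$, order its vertices, and take a simplicial approximation $F'$ of $F$. For a cochain $u$ on $\mathbf R^m$ put
$$\alpha(u)=\pm\,\psi_*\big([N]\cap F'^*u\big).$$
The signs depend only on the degree of $u$ and are chosen so that $\partial\alpha(u)=\alpha(\delta u)$. For the constant 0-cochain we have $\alpha(1)=\pm\psi_*[N]$. Also $\alpha(\tau)=0$ for all but finitely many $\tau$.

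If $\tau$ has codimension $j$, then $\alpha(\tau)$ is a $(k+j)$-chain. Only those $n$-simplices of $N$ which have a face mapped onto $\tau$ contribute to it. On these, $F$ takes values within $\eta/2$ of a fixed vertex of $\tau$. Therefore
$$\|\alpha(\tau)\|_{k+j}\le\|\alpha(\tau)\|_k<b.$$

2) By induction on the codimension $j=0,\dots,m$ we construct a simplicial $(k+j)$-chain $P(\tau)$ and a Lipschitz chain $Q(\tau)$ with
$$\alpha(\tau)-Q(\delta\tau)=P(\tau)+\partial Q(\tau).\tag{2}$$
We require that the simplices of $P(\tau)$ have total weight at most $Cb$, and that $\|Q(\tau)\|_{k+j+1}\le Cb$.

By the preceding step of the induction, the left side of (2) has content at most $Cb$, and its boundary is the simplicial chain $P(\delta\tau)$. For $j=0$ this boundary is zero. So 4.1.A provides $P(\tau)$ and $Q(\tau)$, and moreover $\partial P(\tau)=P(\delta\tau)$.

When the left side of (2) vanishes we take $P(\tau)=Q(\tau)=0$. Then only finitely many of these chains are non-zero, so $P$, $Q$ and (2) extend linearly to all cochains.

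Applying (2) to the cochain 1, we see that $P(1)$ is homologous to a non-zero multiple of $z$. Since $\dim K=n$, it equals that multiple. For small $\varepsilon$ we have $Cb<L^n=R$. Hence no $P(\tau)$ contains a simplex of weight $R$, that is, *all the $P(\tau)$ lie in $K_0$*.

3) We may therefore put $\beta=\theta\circ P$. For $\tau$ of codimension $j$, the chain $\beta(\tau)$ is a cubical $(k+j+1)$-chain in $X$ with $|\beta(\tau)|\le Cb$. By 3.1.A(iii),
$$\beta(1)\ne0.\tag{3}$$

By 3.1.A(i), $\partial\beta(\tau)=\beta(\delta\tau)$ for $j\ge1$. The same identity holds for $j=0$, even when $k=1$. Indeed, $H^m(\mathbf R^m)=0$, so a top-dimensional $\tau$ equals $\delta u$ for some cochain $u$. Then $\beta(\tau)=\partial\beta(u)$ is a cycle.

4) Again by induction on $j$, we construct cubical chains $\gamma(\tau)$ in $X$ with
$$\beta(\tau)-\gamma(\delta\tau)=\partial\gamma(\tau),\qquad|\gamma(\tau)|\le CL^{j+1}b.\tag{4}$$
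By the preceding step of the induction, the left side is a $(k+j+1)$-cycle. It involves at most
$$CL^jb=C\varepsilon L^{k+j+1}$$
cubes. There are at most $n$ steps, so we can fix $\varepsilon=\varepsilon(n)$ with $C\varepsilon<1$ in all of them. Then 4.2.A provides $\gamma(\tau)$. As before, we fill the zero cycle by zero, so that the identity in (4) extends to all cochains.

For $j=m$ the chain $\gamma(\tau)$ has dimension $n+2$, and so it vanishes. Applying (4) to the cochain 1 gives
$$\beta(1)=\gamma(\delta1)=0,$$
which contradicts (3). This proves 2.2.B, and with it Theorems 1.2.A and 1.2.B. $\square$
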